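\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Question}[Theorem]{Question}
\def\pp{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\OO{{\mathcal O}}
\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\begin{center}
{\Large\sc De Jonqui\`eres maps and quotients of Cremona groups\\[3pt] over an arbitrary field}
\footnotetext{Mathematics Subject Classification 2020: 14E07, 14E05, 13A18, 13P15, 20E06.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
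One proves that, for every field $k$ and every $n\geq 3$, the Cremona group of $\pp^n_k$ maps onto a free product of infinitely many groups of order two, by a split homomorphism that kills all linear maps and all de Jonqui\`eres maps. Thus the group is not simple and is not generated by these maps. Over subfields of $\CC$ this is due to Blanc, Lamy and Zimmermann, whose proof rests on the minimal model program and the boundedness of Fano varieties. The present proof uses neither of these, nor resolution of singularities. Its main tool is the resultant of two binary forms, and it gives explicit bounds and examples in every characteristic.
\end{abstract}

\section{Introduction and notation}

Let $k$ be a field and let $n\geq 3$. The birational maps of $\pp^n_k$ onto itself form the {\em Cremona group} $\Cr_n(k)$. Through $\mathfrak G\mapsto(\mathfrak G^{-1})^*$ we identify it with the group of $k$-automorphisms of $L=k(x_1,\ldots,x_n)$, the affine coordinates being obtained by setting $x_0=1$. By an {\em $x_n$-monoid} we mean a form in $k[x_0,\ldots,x_n]$ of degree at most one in $x_n$. Two monoids $f=f'+f''x_n$ and $g=g'+g''x_n$ have resultant $\Res(f,g)=f''g'-f'g''$.

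\begin{Definition}\label{dJ}
A {\em de Jonqui\`eres map} is a Cremona map
$$\mathfrak J=(g_0f:\cdots:g_{n-1}f:g),$$
where $g_0,\ldots,g_{n-1}\in k[x_0,\ldots,x_{n-1}]$ have no common factor and define a Cremona map of $\pp^{n-1}$, while $f,g$ are $x_n$-monoids with $\Res(f,g)\neq0$.
\end{Definition}

These are the stellar maps of Pan \cite{Pan}. They form the stabilizer $\PGL_2(K_0)\rtimes\Cr_{n-1}(k)$ of the subfield $K_0=k(x_1,\ldots,x_{n-1})$.

Hassanzadeh and Simis \cite{HS} studied parametrizations of hypersurfaces of this same shape, in any characteristic, and reduced their implicitization to data of the underlying Cremona map. Since any two birational parametrizations of a hypersurface differ by a Cremona map, one would like to know whether every Cremona map can in turn be built from de Jonqui\`eres maps and linear changes of coordinates. In the plane over an algebraically closed field this is so, by the Noether--Castelnuovo theorem. In higher dimension the question is raised by Pan and Simis \cite{PS}. A related problem, going back to Enriques, asks whether Cremona groups are simple.

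The plane Cremona group is not simple, by Cantat--Lamy \cite{CL} for algebraically closed fields and by Lonjou \cite{Lo} in general. For $n\geq3$ and $k\subset\CC$, both questions were answered in the negative by Blanc, Lamy and Zimmermann \cite{BLZ}. They use the relations in the Sarkisov program together with Birkar's boundedness theorem. Over $\CC$, further quotients were found by Zikas \cite{Zi} for $n=3$, with explicit examples, and by Blanc, Schneider and Yasinsky \cite{BSY} for $n\geq4$. Lin and Shinder \cite{LS} obtained homomorphisms onto $\ZZ$ for $n\geq5$ over infinite fields, for $n\geq4$ over subfields of $\CC$, and for $n=3$ over number fields and certain function fields. To our knowledge both questions have remained open in general, for instance for $\pp^3$ over an algebraically closed field of positive characteristic.

Here we settle them over all fields. The main result, Theorem~\ref{main}, says:

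\begin{quote}
{\em For every field $k$ and every $n\geq3$ there is a split surjection
$$\Cr_n(k)\longrightarrow \ZZ/2*\ZZ/2*\ZZ/2*\cdots$$
whose kernel contains all linear maps and all de Jonqui\`eres maps.}
\end{quote}

It is deduced from a rigidity inequality (Theorem~\ref{rigidity}) and from a homomorphism $\Theta$ built on that inequality (Theorem~\ref{hom}). On a de Jonqui\`eres map, $\Theta$ is read off the factorization of $\Res(f,g)$ (Theorem~\ref{split}). The method also gives something new over $\CC$. Where \cite{BLZ} needs hypersurfaces whose covering gonality exceeds a constant coming from the boundedness theorem, we only ask for degree greater than $4n$ and multiplicities at most $4$. In particular, rational hypersurfaces are allowed.

Several ideas are borrowed. The form of the target of $\Theta$, and the use of involutions of conics to reach it, come from \cite{BLZ}; see \cite{LZ,Sch} for the plane over nonclosed fields. Theorem~\ref{rigidity} is a version of Sarkisov's rigidity theorem for conic bundles with $4K+\Delta$ effective \cite{Sa}. Interpolating between two linear systems is the point of view of Hacon--McKernan \cite{HM}. Resultants on the tree of $\PGL_2$ are familiar in arithmetic dynamics \cite{Ru}.

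The text is arranged as follows.

Section~\ref{background} collects facts on valuations. It attaches a tree to each conic fibration of $\pp^n$ and each suitable hypersurface in its base. The edges of these trees are called walls, and every linear system has a slope along each wall.

Section~\ref{inequality} shows that a system with slope zero along a wall determines the conic fibration of that wall. The proof writes down pluricanonical forms by means of a resultant.

In Section~\ref{quotients} one records the walls crossed between two homaloidal systems. This defines $\Theta$, which is then evaluated in two cases, according as the conic is split or not.

Up to Theorem~\ref{main}, the field $k$ is algebraically closed, of characteristic $p\geq0$.

\section{Valuative background}\label{background}

\subsection{Prime divisors and differential forms}

Let $E/k$ be a finitely generated field of transcendence degree $r$, and set $\omega_E=\bigwedge^r\Omega_{E/k}$. A {\em prime divisor} of $E$ is a valuation of $E/k$ with value group $\ZZ$ whose residue field has transcendence degree $r-1$. Equivalently, it is the order of vanishing along a hypersurface of some smooth variety with function field $E$. Hence a form $\theta\in\omega_E^{\otimes m}$ has a well-defined order $v(\theta)$ at each prime divisor $v$.

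The next lemma is standard. We recall its proof to make clear that it holds in every characteristic.

\begin{Lemma}\label{discrepancy}
Let $X$ be a smooth variety and let $v$ be a prime divisor of $k(X)$ with center $\xi\in X$. Let $a_X(v)$ be the order at $v$ of a local generator of $\omega_X$ at $\xi$.
\begin{enumerate}
\item[{\rm (a)}] If $\xi$ has codimension at least $2$ and the ideal $\mathfrak a\subset\OO_{X,\xi}$ has order at most $m$, then $v(\mathfrak a)\leq m\,a_X(v)$.
\item[{\rm (b)}] If $\Delta$ is a reduced divisor with simple normal crossings, then $v(\Delta)\leq a_X(v)+1$. Equality implies that $\xi$ is the generic point of a stratum of $\Delta$ and that $v$ is monomial in the local equations of $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Zariski's lemma \cite[Lemma 2.45]{KM}, the quadratic transforms along $v$ form a finite chain $\OO_{X,\xi}=R_0\subset\cdots\subset R_s=\OO_v$ of regular local rings, with $\dim R_i\geq2$ for $i<s$. Let $\mathfrak m_i$ be the maximal ideal of $R_i$.

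(a) Choose $f\in\mathfrak a$ of order at most $m$. The orders $\mu_i$ of its successive strict transforms do not increase, so
$$v(f)=\sum_{i<s}\mu_i\,v(\mathfrak m_i)\leq m\sum_{i<s}(\dim R_i-1)\,v(\mathfrak m_i)=m\,a_X(v).$$

(b) Follow a local generator of $\omega_X(\Delta)$ along the chain. Its divisor keeps simple normal crossings. Its pole order along each new divisor is the sum of the pole orders along the components through the center, minus $\dim R_i-1$. This is at most $1$, and it equals $1$ only if the center is an intersection of $\dim R_i$ polar components. Each center lies on the preceding exceptional divisor. Therefore, if there is a pole at $v$, all the centers are such intersections, and $v$ is monomial.
\end{proof}

\begin{Definition}\label{largedef}
Let $K$ be a purely transcendental extension of $k$ of degree $n-1$. A prime divisor $w$ of $K$ is {\em large} if, for some identification $K=k(\pp^{n-1})$, it is the order along an irreducible hypersurface $\Gamma$ of degree $d>4n$ all of whose points have multiplicity at most $4$.
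\end{Definition}

For a large $w$, set
$$\Sigma_w=\{\theta\in\omega_K^{\otimes4}\ :\ w(\theta)\geq-1\ \text{ and }\ w'(\theta)\geq0\text{ for every prime divisor }w'\neq w\}.$$

\begin{Lemma}\label{large}
With the notation of Definition~{\rm\ref{largedef}}, one has:
\begin{enumerate}
\item[{\rm (a)}] $\Sigma_w=H^0(\pp^{n-1},\omega^{\otimes 4}(\Gamma))\simeq H^0(\pp^{n-1},\OO(d-4n))$. In particular, the ratios of elements of $\Sigma_w$ generate $K$.
\item[{\rm (b)}] The pair $(K,w)$ determines $\Gamma$ up to projective equivalence.
\item[{\rm (c)}] For every choice of generators $K=k(t_1,\ldots,t_{n-1})$, the center of $w$ on the corresponding $\pp^{n-1}$ is a hypersurface. It is not a hyperplane, and its affine equation involves $t_{n-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) follows from Lemma~\ref{discrepancy}(a) with $m=4$. By (a), the space $\Sigma_w$ defines a Veronese embedding of $\pp^{n-1}$. This recovers the model $\pp^{n-1}$, and hence $\Gamma$, from $(K,w)$, which gives (b).

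For (c), if the center were a hyperplane or had codimension at least $2$, then $\Sigma_w\neq0$ would embed in $H^0(\pp^{n-1},\OO(1-4n))=0$. If the center had equation $c(t_1,\ldots,t_{n-2})=0$, then it would have codimension $2$ for the generators $t_1,\ldots,t_{n-2},ct_{n-1}$.
\end{proof}

\subsection{Conic subfields}

A {\em conic subfield} is a field $k\subset K\subset L$ such that $L$ is the function field of a smooth conic $Q$ over $K$. It is {\em split} if $Q(K)\neq\emptyset$. A conic subfield is algebraically closed in $L$, so no conic subfield properly contains another.

One has $\omega_L=\Omega_{L/K}\otimes_K\omega_K$. Elements of $\Omega_{L/K}^{\otimes m}$ will be called {\em $m$-differentials}. Let $\eta\neq0$ be one, and let $0\neq\theta\in\omega_K^{\otimes m}$. A prime divisor $v$ of $L$ is of one of two kinds.
\begin{itemize}
\item It is {\em horizontal} if it is trivial on $K$. These are the closed points of $Q$, and $v(\eta):=v(\eta\theta)$ is the usual order of $\eta$ on $Q$.
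\item Otherwise it is {\em vertical}. Then $v|_K=e\,w$, where $e\geq1$ and $w$ is a prime divisor of $K$, because the residue extension has transcendence degree at most one. We set $v(\eta):=v(\eta\theta)-e\,w(\theta)$, which does not depend on $\theta$.
\end{itemize}

If $Q$ has a point over an extension $K'$ of $K$, a {\em coordinate} over $K'$ is an element $y$ with $K'(Q)=K'(y)$. A discrete valuation $w'$ of $K'$ then has a {\em Gauss extension} $w'_y$, whose value on a polynomial in $y$ is the least value of its coefficients. When $K'/K$ is finite and $w'$ is a prime divisor, the order of $\eta$ at $w'_y$ is $w'_y(\eta/dy^m)$, since $\pp^1$ is smooth over $\OO_{w'}$.

\begin{Lemma}\label{basechange}
Let $v$ be a vertical prime divisor lying over $w$.
\begin{enumerate}
\item[{\rm (a)}] Let $K'/K$ be finite and let $w'$ lie over $w$. There is a prime divisor $v'$ of $K'(Q)$ lying over both $v$ and $w'$. For any such $v'$, with $v'|_L=c\,v$, every $m$-differential $\eta\neq 0$ satisfies $v'(\eta)\leq c\,v(\eta)$.
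\item[{\rm (b)}] One can choose $K',w',v'$ so that $v'=w'_y$ for some coordinate $y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Realize $v,w,w'$ as hypersurfaces of smooth varieties $X,B,B'$. After shrinking, there are flat morphisms $X\to B$ and $B'\to B$, the latter quasi-finite. The scheme $Y=X\times_BB'$ is flat over $B'$ with integral generic fiber, so it is a variety. It is a local complete intersection, and by adjunction $\omega_Y\otimes\omega_{B'}^{-1}$ is the pullback of $\omega_X\otimes\omega_B^{-1}$.

There are points of $Y$ lying over the centers of both $v$ and $w'$, and they have codimension one. The $v'$ in question are the hypersurfaces above them in the normalization $\nu:Y^\nu\to Y$. In codimension one, $\omega_{Y^\nu}$ is $\nu^*\omega_Y$ multiplied by the conductor ideal \cite[Proposition 2.3]{Re}. Thus $c\,v(\eta)-v'(\eta)$ is the order of the conductor at $v'$, which is nonnegative.

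(b) Extend $v$ to $\overline K(Q)=\overline K(z)$. Some unit $f$ of this valuation has residue transcendental over the residue field of $\overline K$. Both value groups are $\mathbb Q$, so $f$ is a constant times a product of integer powers of units of the form $(z-\alpha)/\beta$. One of these units, say $y$, has transcendental residue, which means that the valuation is the Gauss extension for $y$. Take for $K'$ a finite extension over which $y$ is defined.
\end{proof}

\subsection{Resultants, trees and walls}

A {\em linear system} is a nonzero finite-dimensional $k$-subspace $V\subset L$. It is {\em birational} if the ratios of its elements generate $L$. We write $v(V)=\min_{f\in V}v(f)$, and $VV'$ for the span of all products, so that $v(VV')=v(V)+v(V')$.

Let $K$ be a conic subfield. The degree of the invertible sheaf generated by $V$ on $Q$ is
$$m=\deg_KV:=-\sum_{P\in Q}[K(P):K]\,v_P(V).$$
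It is additive under products and nonnegative. It vanishes exactly when all ratios of elements of $V$ lie in $K$.

Divisors of degree zero on $Q$ are principal. Hence there is an $m$-differential $\eta=\eta_V$, unique up to $K^*$, such that
\begin{equation}\label{eta}
v_P(\eta)=2\,v_P(V)\quad\text{for all closed points }P\in Q.
\end{equation}
The quotients $f/\eta$, for $f\in V^2$, are global sections of $T_Q^{\otimes m}$ with no common zero. In a coordinate $y$ they read
$$f/\eta=\Big(\sum_{i=0}^{2m}c_iy^i\Big)\,\partial_y^{\,m},$$
so they are binary forms of degree $2m$.

If $m\geq1$, choose two of these forms with no common zero and let $\rho$ be their resultant. A change of coordinate acts on the forms through ${\rm Sym}^{2m}\otimes\det^{-m}$. The resultant has degree $4m$ in the coefficients and weight $4m^2$, so $\rho$ does not depend on $y$. As $Q$ splits over a Galois extension, it follows that $\rho\in K^*$.

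Let $w'$ be a discrete valuation on a field over which $y$ is defined. Denote by $h_V(y)$ the least value $w'(c_i)$, taken over all $i$ and all $f\in V^2$. Then
\begin{equation}\label{height}
h_V(y)=2\,w'_y(V)-w'_y(\eta/dy^m),
\end{equation}
and for $m\geq 1$ the homogeneity of the resultant gives
\begin{equation}\label{bound}
4m\,h_V(y)\leq w'(\rho).
\end{equation}

\begin{Definition}
A pair $(K,w)$ is {\em admissible} if $K$ is a conic subfield, purely transcendental over $k$, if $w$ is a large prime divisor of $K$, and if $Q$ has a point over the completion $K_w$.
\end{Definition}

Let $(K,w)$ be admissible and let $\pi\in K$ be a uniformizer. The coordinates over $K_w$, taken modulo $\PGL_2(\widehat\OO_w)$, are the vertices of the Bruhat--Tits tree $\mathcal T_{K,w}$ \cite[II.1]{Se}. Its edges are the pairs represented by $\{y,y/\pi\}$. The neighbors of a vertex correspond to the rational points of the reduction of $\pp^1$. An element $g\in\PGL_2(K_w)$ moves each vertex by a distance congruent to $w(\det g)$ modulo $2$.

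The integer $h_V(y)$ depends only on the vertex of $y$. Changing $\eta$ adds a constant to the function $h_V$.

\begin{Definition}
A {\em wall} is an edge $W=\{y,y'\}$ of the tree of some admissible pair $(K,w)$; we say that $W$ {\em belongs to} $K$. Once $W$ is oriented, the {\em slope} of $V$ is $b_W(V)=h_V(y')-h_V(y)$. The system $V$ is {\em balanced} at $W$ if $b_W(V)=0$.
\end{Definition}

By (\ref{height}), one has $b_W(VV')=b_W(V)+b_W(V')$ and $b_W(fV)=b_W(V)$ for $f\in L^*$. Moreover, $b_W(V)=0$ if $V\subset K$.

\section{The search for a rigidity inequality}\label{inequality}

Throughout this section $V$ is a birational system, balanced at a wall $\{y,y/\pi\}$ of $\mathcal T_{K,w}$. Put $m=\deg_KV\geq1$, and let $\eta,\rho$ be as above. Multiplying $\eta$ by a power of $\pi$, we assume that $h_V(y)=h_V(y/\pi)=0$.

\subsection{Local estimates}

For a vertical prime divisor $v$, set $\varphi(v)=2v(V)-v(\eta)$. The same notation is used after a finite extension of $K$. Lemma~\ref{basechange}(a) then reads
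\begin{equation}\label{phi}
c\,\varphi(v)\leq\varphi(v').
\end{equation}

\begin{Proposition}\label{local}
With this notation, one has:
\begin{enumerate}
\item[{\rm (a)}] $4m\,\varphi(v)\leq v(\rho)$ for every vertical $v$.
\item[{\rm (b)}] $\varphi(v)\leq0$ for every $v$ lying over $w$.
\item[{\rm (c)}] $w(\rho)\geq m^2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Choose a Gauss extension $v'$ over $v$, as in Lemma~\ref{basechange}(b). By (\ref{height}) and (\ref{bound}), $4m\,\varphi(v')\leq v'(\rho)=c\,v(\rho)$. Now apply (\ref{phi}).

(b) We first descend the wall to a finite extension of $K$. Take a separable morphism $Q\to\pp^1_K$. By the implicit function theorem, the image of $Q(K_w)$ contains a nonempty open subset of $\pp^1(K_w)$, hence a $K$-point. So $Q$ has a point over a finite extension $K'$ of $K$ contained in $K_w$. Let $w'$ be the induced prime divisor of $K'$; it has uniformizer $\pi$. Since $\PGL_2(K')$ is dense in $\PGL_2(K_w)$ and stabilizers of edges are open, we may take $y$ to be a coordinate over $K'$.

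Let $\mathcal Q$ be the blowup of $\pp^1_{\OO_{w'}}$ at the point $(\pi,y)$. This is a regular scheme of dimension two, whose local rings are local rings of smooth $k$-varieties. Its closed fiber consists of two projective lines, with valuations $w'_y$ and $w'_{y/\pi}$. The relative anticanonical sheaf $\omega^{-1}$ has degree $1$ on each of them.

By (\ref{eta}) and the normalization of $\eta$, the quotients $f/\eta$ with $f\in V^2$ are global sections of $\omega^{-m}$, and their base ideal $\mathfrak a$ has no divisorial component. On each of the two lines, one of these sections restricts to a nonzero form of degree $m$. Hence $\mathfrak a$ has order at most $m$ at every closed point.

Let $v'$ lie over $v$ and $w'$. If its center on $\mathcal Q$ is one of the two lines, then $\varphi(v')=0$. Otherwise the center is a closed point, and Lemma~\ref{discrepancy}(a) gives
$$\varphi(v')=v'(\mathfrak a)-m\,a_{\mathcal Q}(v')\leq0.$$
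Conclude by (\ref{phi}).

(c) Passing from $y$ to $y/\pi$ replaces $c_i$ by $\pi^{i-m}c_i$. Thus $w(c_i)\geq\max(0,m-i)$ for both forms defining $\rho$. Their Sylvester matrix has two rows for each $j=0,\ldots,2m-1$, given by the forms multiplied by $y^j$, and one column for each $y^l$ with $0\leq l<4m$. An entry in position $(j,l)$ has value at least $\max(0,m+j-l)$.

In any term of the determinant, the columns $l=0,\ldots,2m-1$ are matched with $2m$ distinct rows. The indices $j$ of these rows add up to at least $m(m-1)$. The term therefore has value at least
$$2m^2+m(m-1)-m(2m-1)=m^2.\qedhere$$
\end{proof}

\subsection{The degrees of a balanced system}

\begin{Theorem}\label{rigidity}
If a birational system $V$ is balanced at a wall belonging to $K$, then
$$\deg_{K_1}V>\deg_KV$$
for every conic subfield $K_1\neq K$.
\end{Theorem}

\begin{proof}
Let $\theta\in\omega_K^{\otimes4m^2}$ be a product of $m^2$ nonzero elements of $\Sigma_w$, and put
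$$\Phi_\theta=\rho\,\eta^{4m}\,\theta\ \in\ \omega_L^{\otimes4m^2}.$$
We claim that
\begin{equation}\label{adjoint}
v(\Phi_\theta)\geq8m\,v(V)\quad\text{for every prime divisor }v\text{ of }L.
\end{equation}
For horizontal $v$ there is equality, by (\ref{eta}). For vertical $v$, with $v|_K=e\,u$, one has
$$v(\Phi_\theta)-8m\,v(V)=v(\rho)-4m\,\varphi(v)+e\,u(\theta).$$
If $u\neq w$, then $u(\theta)\geq0$, and the right side is nonnegative by Proposition~\ref{local}(a). If $u=w$, then $u(\theta)\geq-m^2$, and it is nonnegative by parts (b) and (c). This proves the claim.

Condition (\ref{adjoint}) makes no reference to $K$, so we may read it on the conic $Q_1$ of $K_1$. Divide the forms $\Phi_\theta$ by a fixed nonzero element of $\omega_{K_1}^{\otimes4m^2}$. They become $4m^2$-differentials on $Q_1$. By (\ref{adjoint}), these are nonzero global sections of an invertible sheaf of degree
$$-8m^2+8m\deg_{K_1}V.$$
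Hence $\deg_{K_1}V\geq m$. If equality holds, all ratios $\Phi_\theta/\Phi_{\theta'}=\theta/\theta'$ lie in $K_1$. These ratios generate $K$, by Lemma~\ref{large}(a). Thus $K\subset K_1$, and so $K=K_1$.
\end{proof}

Call a linear system {\em unbalanced} if it is birational and is balanced at no wall. Write $H=\langle1,x_1,\ldots,x_n\rangle$ for the system of hyperplanes.

\begin{Corollary}\label{nocross}
{\rm (a)} All walls at which a given birational system is balanced belong to the same conic subfield.

{\rm (b)} The system $gH$ is unbalanced for every $g\in\Cr_n(k)$.
\end{Corollary}

\begin{proof}
Part (a) is immediate. For (b), note that $H$ has the least possible degree, namely $1$, on two distinct conic subfields: $K_0$ and $k(x_2,\ldots,x_n)$. So $H$ is unbalanced. All our constructions are equivariant under $\Cr_n(k)$, hence $gH$ is unbalanced too.
\end{proof}

\section{The search for quotients}\label{quotients}

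\subsection{The wall-crossing homomorphism}

A wall $W$ {\em separates} two unbalanced systems $U,U'$ if $b_W(U)$ and $b_W(U')$ have opposite signs. In that case the birational system $U^cU'^{c'}$ is balanced at $W$ for suitable integers $c,c'>0$.

\begin{Lemma}\label{finite}
Let $U,U'$ be unbalanced.
\begin{enumerate}
\item[{\rm (a)}] On each tree $\mathcal T_{K,w}$, the function $h_U$ attains its maximum at a single vertex, the {\em apex} of $U$. The edges of the tree that separate $U$ and $U'$ are those of the path joining their apexes.
\item[{\rm (b)}] If a wall belonging to $K$ separates $U$ and $U'$, then no conic subfield $K_1\neq K$ satisfies both $\deg_{K_1}U\leq\deg_KU$ and $\deg_{K_1}U'\leq\deg_KU'$.
\item[{\rm (c)}] Only finitely many walls separate $U$ and $U'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Let $m=\deg_KU$. The integer-valued function $h_U$ is bounded above by (\ref{bound}), and it takes different values at adjacent vertices.

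Normalize $h_U(y)=0$ at a given vertex, and choose a form $f/\eta$ with nonzero reduction. If $h_U(y/\pi)>0$, then $w(c_i)>0$ for $i\leq m$. So the reduction vanishes to order greater than $m$ at the point corresponding to the neighbor $y/\pi$. A form of degree $2m$ has at most one such point. Thus each vertex has at most one higher neighbor. It follows that $h_U$ strictly decreases along every path without backtracking that starts at a maximum. Both assertions follow.

(b) Apply Theorem~\ref{rigidity} to $U^cU'^{c'}$.

(c) By (b), the pairs $(\deg_KU,\deg_KU')$ of the subfields $K$ that carry a separating wall are distinct and pairwise incomparable in $\mathbb N^2$. So there are finitely many such $K$.

Fix one of them, and write $K=k(\pp^{n-1})$. Over a dense open set $B\subset\pp^{n-1}$, the conic is smooth, the sections in $U^2/\eta_U$ and $U'^2/\eta_{U'}$ are regular, and the two resultants are units. By Lemma~\ref{large}(c), all but finitely many admissible $w$ are hypersurfaces meeting $B$. For these, the smooth conic over $\widehat\OO_w$ is a projective line, and so defines a vertex. Both $h_U$ and $h_{U'}$ are nonnegative there, while by (\ref{bound}) they are nowhere positive. Hence the two apexes coincide. Each of the remaining $w$ contributes finitely many walls, by (a).
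\end{proof}

Write $[K]$ and $[K,w]$ for orbits under $\Cr_n(k)$. Let $A_{[K]}$ be the vector space over $\ZZ/2$ with basis the orbits of admissible pairs lying over $[K]$. Let $\mathcal A$ be the free product of the groups $A_{[K]}$. The {\em label} of an edge of $\mathcal T_{K,w}$ is the element $[K,w]\in\mathcal A$.

Let $U,U'$ be unbalanced. Each separating wall $W$ is crossed at the time $s\in(0,1)$ given by
$$(1-s)\,b_W(U)+s\,b_W(U')=0.$$
Define $\lambda(U,U')\in\mathcal A$ as the product of the labels of the separating walls, in order of crossing. Crossing times are rational. Hence, by Corollary~\ref{nocross}(a), walls crossed at the same time have commuting labels, and the product is well defined.

\begin{Theorem}\label{hom}
For unbalanced $U_0,U_1,U_2$ one has $\lambda(U_0,U_1)\lambda(U_1,U_2)=\lambda(U_0,U_2)$. Consequently,
$$\Theta:\Cr_n(k)\longrightarrow\mathcal A,\qquad\Theta(g)=\lambda(H,gH),$$
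is a homomorphism. It is trivial on $\PGL_{n+1}(k)$.
\end{Theorem}

\begin{proof}
Consider a triangle with vertices marked $U_0,U_1,U_2$. Each oriented wall $W$ defines an affine function on it, with the nonzero integer values $b_W(U_i)$ at the vertices. If this function has a zero, then $W$ separates one vertex $U_i$ from the other two, and the zero set is a segment. Let $S_i$ be the set of walls cutting off $U_i$ in this way. It is finite, by Lemma~\ref{finite}(c).

If two segments meet, they meet at a rational point. Then some birational system $U_0^{c_0}U_1^{c_1}U_2^{c_2}$ is balanced at both walls. By Corollary~\ref{nocross}(a), their labels commute.

Let $\sigma_i$ be the product of the labels of $S_i$, in the order in which they are met along a side starting at $U_i$. Two walls met in opposite orders along the two sides have intersecting segments. So $\sigma_i$ does not depend on the side.

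Along the side from $U_i$ to $U_j$ one crosses the walls of $S_i\cup S_j$. If a wall of $S_j$ is crossed no later than a wall of $S_i$, then their segments meet, so the labels can be interchanged. Since labels have order two, we obtain $\lambda(U_i,U_j)=\sigma_i\sigma_j^{-1}$. This proves the first assertion.

Labels are orbits, so $\lambda(gU,gU')=\lambda(U,U')$. Therefore
$$\Theta(gg')=\lambda(H,gH)\,\lambda(gH,gg'H)=\Theta(g)\Theta(g').$$
Finally, if $g$ is linear, then $gH=fH$ for some $f\in L^*$, and no wall separates $H$ from $fH$.
\end{proof}

\begin{Corollary}\label{fiberwise}
Let $U$ be unbalanced, and let $K$ be a conic subfield with $\deg_KU\leq\deg_{K_1}U$ for all conic subfields $K_1$. If $gK=K$, then every wall separating $U$ and $gU$ belongs to $K$. If moreover $g$ is the identity on $K$, then
$$\Theta(g)=\gamma\,\Big(\sum_w w(\det g)\,[K,w]\Big)\,\gamma^{-1},\qquad\gamma=\lambda(H,U).$$
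Here the sum runs over the admissible pairs $(K,w)$, and $g$ is viewed in $\PGL_2(K_w)$.
\end{Corollary}

\begin{proof}
The subfield $K=gK$ also minimizes the degree of $gU$, so the first assertion follows from Lemma~\ref{finite}(b). If $g$ is the identity on $K$, it acts on each $\mathcal T_{K,w}$ and takes the apex of $U$ to that of $gU$. By Lemma~\ref{finite}(a), $\lambda(U,gU)$ is the displayed sum. Finally, $\Theta(g)=\lambda(H,U)\,\lambda(U,gU)\,\lambda(gU,gH)$.
\end{proof}

\subsection{The split case}

Every large prime divisor of $K_0$ gives an admissible pair, and by Lemma~\ref{large}(c) it is the order along a hypersurface $\Gamma\subset\pp^{n-1}$. We call such a hypersurface large, and write $[\Gamma]=[K_0,\ord_\Gamma]$. Thus $A_{[K_0]}$ has as a basis the Cremona equivalence classes of large hypersurfaces.

\begin{Theorem}\label{split}
For a de Jonqui\`eres map $\mathfrak J=(g_0f:\cdots:g_{n-1}f:g)$ one has
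$$\Theta(\mathfrak J)=\sum_{\Gamma\ {\rm large}}\ord_\Gamma\big(\Res(f,g)\big)\,[\Gamma]\ \in\ A_{[K_0]}.$$
\end{Theorem}

\begin{proof}
In affine coordinates, $\mathfrak J$ is the composite of two maps. The first is $x_n\mapsto g/(g_0f)$, an element of $\PGL_2(K_0)$. The second, say $\mathfrak G$, acts on $x_1,\ldots,x_{n-1}$ and fixes $x_n$.

Let $w$ be large. By Lemma~\ref{large}(c), the functions $x_i$ and $g_i/g_0$, for $1\leq i<n$, are units at $w$. As the $g_i$ have no common factor, $w(g_0)=0$. The first map has determinant $\pm g_0\Res(f,g)$. By Corollary~\ref{fiberwise} with $U=H$, its image under $\Theta$ is the stated sum.

It remains to see that $\Theta(\mathfrak G)=1$. One may take $\eta_H=dx_n$. The forms in $H^2/\eta_H$ are then integral in the coordinate $x_n$, and two of them, $1$ and $x_n^2$, have resultant $1$. By (\ref{bound}), the apex of $H$ is $x_n$ in every tree of $K_0$. By equivariance, so is the apex of $\mathfrak GH$. By Corollary~\ref{fiberwise}, no wall separates $H$ and $\mathfrak GH$.
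\end{proof}

\begin{Example}
Let $F=0$ be a smooth hypersurface of degree $4n+1$ in $\pp^{n-1}$. Then the map $x_n\mapsto F(1,x_1,\ldots,x_{n-1})\,x_n$ is not a product of commutators in $\Cr_n(k)$. For $n=3$ the same holds when $F=0$ is a nodal rational plane curve of degree $13$.
\end{Example}

\subsection{The non-split case}

Write $y_1=x_{n-1}$ and $y_2=x_n$. Let $a\in k[x_1,\ldots,x_{n-2}]$ be a polynomial of degree $d\geq1$ whose homogenization defines a smooth hypersurface in $\pp^{n-2}$. Put
$$N(y_1,y_2)=ay_1^2+ay_1y_2+y_2^2,\qquad t=N(y_1,y_2),\qquad K_a=k(x_1,\ldots,x_{n-2},t).$$
Then $K_a$ is a conic subfield, whose conic $Q_a$ is given by
$$q(z)=az_1^2+az_1z_2+z_2^2-tz_0^2.$$
In every characteristic, this conic is smooth wherever $t\,a\,(a-4)\neq0$.

Say that a conic has {\em good reduction} at $w$ if it extends to a smooth conic over $\widehat\OO_w$, and {\em bad reduction} otherwise.

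\begin{Proposition}\label{classes}
Each $K_a$ is non-split. The subfields $K_a$ with $a=1+x_1^d+\cdots+x_{n-2}^d$, where $d\neq0$ in $k$, lie in infinitely many orbits of $\Cr_n(k)$.
\end{Proposition}

\begin{proof}
On the model $\pp^{n-2}\times\pp^1$ of $K_a$, consider the simple normal crossing divisor $\Delta=\{a=0\}\cup\{t=0\}\cup\{t=\infty\}$. Let $w$ be a prime divisor that is monomial at the generic point of a stratum of $\Delta$. Then $w(a)\geq0$, and the integers $w(a),w(t)$ are coprime. We claim that, for $z\in K_a^3$,
\begin{equation}\label{aniso}
w(q(z))=\min\{w(az_1^2),\,w(z_2^2),\,w(tz_0^2)\}.
\end{equation}

Suppose first that $w(a)>0$ and $z\neq0$. Then $w(az_1z_2)$ exceeds this minimum. Initial forms for $w$ lie in a field $\kappa(\bar a,\bar t)$, in which the initial forms $\bar a,\bar t$ are independent variables over $\kappa$. No nontrivial relation $\bar aZ_1^2+Z_2^2-\bar tZ_0^2=0$ holds in that field, because the lexicographic leading exponents of its nonzero terms are distinct modulo $2$. This proves (\ref{aniso}) in this case.

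In particular, $N$ is anisotropic over $k(x_1,\ldots,x_{n-2})$. In the remaining case $w(a)=0$ and $w(t)=\pm1$, the value $w(N(z_1,z_2))$ is therefore $2\min\{w(z_1),w(z_2)\}$, while $w(tz_0^2)$ is odd. So (\ref{aniso}) holds again.

By continuity, (\ref{aniso}) holds over the completion. Thus $q$ is anisotropic there and takes values of both parities. If $Q_a$ had good reduction, that reduction would be anisotropic by Hensel's lemma, and all values of $q$ would have the same parity. So $Q_a$ has bad reduction at $w$. In particular, $K_a$ is non-split.

For a purely transcendental conic subfield $K$, consider the forms $\theta\in\omega_K$ with $w(\theta)\geq0$ at every prime divisor of good reduction and $w(\theta)\geq-1$ at all others. Let $\delta(K)$ be the dimension of this space. It depends only on $[K]$. It is finite, because only finitely many hypersurfaces of $\pp^{n-1}$ have bad reduction. By Lemma~\ref{discrepancy}(b) and what we have just proved,
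$$\delta(K_a)\geq\dim H^0(\pp^{n-2}\times\pp^1,\omega(\Delta))=\dim H^0(\pp^{n-2},\OO(d-n+1)).$$
The right side tends to infinity with $d$.
\end{proof}

Choose an integer $e>2n$, with $e\equiv1\pmod p$ if $p>0$, and set
$$f=t^e+x_1^e+\cdots+x_{n-2}^e.$$
Let $\iota_{a,e}$ be the involution of $Q_a$ given by projection from the point $u=(z_0,z_1,z_2)=(1,0,f)$. It is induced by the reflection $z\mapsto z-\beta(z,u)\,u/q(u)$, where $\beta$ is the polar form of $q$. As a Cremona map, it fixes $x_1,\ldots,x_{n-2}$ and is given by
\begin{equation}\label{iota}
(y_1,y_2)\longmapsto\big(\tau y_1,\ f+\tau(y_2-f)\big),\qquad\tau=\frac{f^2-t}{N(y_1,\,y_2-f)}.
\end{equation}

\begin{Proposition}\label{involution}
The polynomial $q(u)=f^2-t$ defines a prime divisor $w_e$ of $K_a$ such that $(K_a,w_e)$ is admissible. The orbits $[K_a,w_e]$ are distinct for distinct $e$. Moreover,
$$\Theta(\iota_{a,e})=\gamma_a\,[K_a,w_e]\,\gamma_a^{-1},$$
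where $\gamma_a\in\mathcal A$ does not depend on $e$.
\end{Proposition}

\begin{proof}
Let $\Gamma_e\subset\pp^{n-1}$ be the hypersurface $f^2=t$, of degree $2e>4n$. Through $s=f$, its affine part is isomorphic to the hypersurface
$$x_1^e+\cdots+x_{n-2}^e+s^{2e}-s=0.$$
This equation is monic in $x_1$, and it becomes an Eisenstein polynomial at $s$ when the other $x_i$ are set to zero. So $\Gamma_e$ is integral. The derivative $2es^{2e-1}-1$ has no multiple root, so affine points have multiplicity at most $2$. On the hyperplane at infinity, the equation of $\Gamma_e$ restricts to the square of a smooth Fermat form, so the same bound holds there.

Hence $w_e=\ord_{\Gamma_e}$ is large, and Lemma~\ref{large}(b) shows that $e$ is determined by the orbit. The reduction of $Q_a$ at $w_e$ is smooth and contains the reduction of $u$. By Hensel's lemma, the pair is admissible.

Let $B=\langle1,x_1,\ldots,x_{n-2},t\rangle$ and $U=HB$. One has $\deg_{K_a}U=2+0$, while $\deg_{K_1}U\geq1+1$ for every conic subfield $K_1\neq K_a$. By Theorem~\ref{rigidity}, $U$ can be balanced only at a wall $W$ of $K_a$. But there $b_W(U)=b_W(H)\neq0$. So $U$ is unbalanced, and Corollary~\ref{fiberwise} applies with $\gamma_a=\lambda(H,U)$.

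It remains to compute $w(\det\iota_{a,e})$ for admissible $w$. By Lemma~\ref{large}(c), $w$ is not the hyperplane at infinity, nor a component of $t\,a\,(a-4)=0$. So $q$ defines a smooth conic over $\widehat\OO_w$, which has a section. In a suitable basis, $q$ is then a unit multiple of the determinant on $2\times2$ matrices of trace zero. For such matrices,
$$uzu^{-1}=-\big(z-\beta(z,u)\,u/q(u)\big).$$
Thus $\iota_{a,e}$ is the class of the matrix $u$ in $\PGL_2$, and $w(\det u)=w(f^2-t)$. This is $1$ for $w=w_e$ and $0$ otherwise.
\end{proof}

We now drop all assumptions on the ground field.

\begin{Theorem}\label{main}
Let $k$ be any field and let $n\geq3$. There is a surjective homomorphism from $\Cr_n(k)$ onto the free product of a countably infinite family of groups of order two. It admits a section, and its kernel contains all linear maps and all de Jonqui\`eres maps.
\end{Theorem}

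\begin{proof}
Construct $\Theta$ over $\overline k$ and restrict it to $\Cr_n(k)$. By Proposition~\ref{classes}, there are polynomials $a_1,a_2,\ldots$ over the prime field such that the orbits $[K_{a_j}]$ are distinct. They differ from $[K_0]$, since $K_0$ is split.

Write each $\gamma_{a_j}$ as a finite word in the labels. Choose $e_j$ so that $s_j=[K_{a_j},w_{e_j}]$ does not occur in the words $\gamma_{a_1},\ldots,\gamma_{a_j}$. The involution $\iota_j=\iota_{a_j,e_j}$ is defined over the prime field, by (\ref{iota}).

The $s_j$ lie in distinct free factors of $\mathcal A$, so they generate the free product $\mathcal B=\langle s_1\rangle*\langle s_2\rangle*\cdots$. Let $r:\mathcal A\to\mathcal B$ be the retraction that kills all other labels. By Theorems~\ref{hom} and~\ref{split}, $r\Theta$ kills the linear maps and the de Jonqui\`eres maps. By Proposition~\ref{involution},
$$r\Theta(\iota_j)=c_js_jc_j^{-1},\qquad\text{with }c_j\in\langle s_1,\ldots,s_{j-1}\rangle.$$

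By induction on $j$, the endomorphism $\alpha:s_j\mapsto c_js_jc_j^{-1}$ of $\mathcal B$ restricts to an automorphism of each $\langle s_1,\ldots,s_j\rangle$. So $\alpha$ is an automorphism. Then $\alpha^{-1}r\Theta$ sends $\iota_j$ to $s_j$. Since the $\iota_j$ are involutions, $s_j\mapsto\iota_j$ defines a section.
\end{proof}

\begin{Corollary}
For any field $k$ and any $n\geq3$, one has:
\begin{enumerate}
\item[{\rm (a)}] $\Cr_n(k)$ is neither simple nor perfect.
\item[{\rm (b)}] $\Cr_n(k)$ is not generated, even as a normal subgroup, by the linear maps, the de Jonqui\`eres maps and finitely many further elements.
\item[{\rm (c)}] Every countable group generated by involutions is a quotient of $\Cr_n(k)$.
\end{enumerate}
\end{Corollary}

Together with \cite{Lo}, part (a) shows that no Cremona group in dimension at least two is simple, whatever the field.

\begin{Example}
Take $a=x_1$ in (\ref{iota}). By Propositions~\ref{classes} and~\ref{involution}, the image of $\iota_{a,e}$ survives in the quotient of $\mathcal A$ by the normal closure of $A_{[K_0]}$. So $\iota_{a,e}$ is not a product of conjugates of linear maps and de Jonqui\`eres maps, even over $\overline k$. For $n=3$, the exponent $e=7$ serves in characteristics $0$, $2$ and $3$.
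\end{Example}

All quotients obtained here are generated by involutions. The method therefore leaves open the following problem, whose analogue over $\CC$ for $n\geq4$ has a positive answer \cite{LS,BSY}.

\begin{Question}
Let $k$ be algebraically closed. Does $\Cr_3(k)$ admit a homomorphism onto $\ZZ$?
\end{Question}

\end{document}
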